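\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\HH{\mathbb H}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\La{\Lambda}
\def\Om{\Omega^{\rm fr}}
\def\bs{\backslash}
\def\id{{\rm id}}
\def\prf{\noindent{\bf Proof: }}
\def\qed{\hspace*{\fill}$\square$\par\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{A realisation of the stable stems by covers\\ of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\newpage
\section*{Introduction}

The Pontryagin--Thom theorem identifies the stable homotopy groups of spheres with the bordism groups of framed manifolds. It is an old problem to represent their elements by manifolds which arise naturally in geometry \cite{AtiyahSmith,Ossa,SeadeSteer}. Compact Lie groups with their invariant framings do not suffice, since their classes are killed by $72$ \cite{Ossa}. Hyperbolisation \cite{Gromov,DJ,CD,Ontaneda} replaces a manifold by a cobordant one whose curvature is arbitrarily close to $-1$, but in general not constant. In \cite{Chen} closed hyperbolic manifolds are constructed which do not bound; they have non-zero Stiefel--Whitney numbers and so cannot be framed. On the other hand, by a theorem of Sullivan \cite{Sullivan}, every closed hyperbolic manifold has a finite cover which can be framed. This leaves the question of which elements of the stable stems are represented by hyperbolic manifolds.

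We show that in each dimension $n\geq 2$ all of them are, and that the covers of a single manifold are enough. Fix any closed arithmetic hyperbolic $n$-manifold $M$ of simplest type together with a framing. Then \emph{every element of the $n$th stable stem is represented by a connected finite cover of $M$ with the lifted framing}. More generally, the same holds for the framed bordism of an arbitrary path connected space (Theorem \ref{thm:main}). As the framing is never altered, the bordism class is produced by the covering alone. It follows that there are hyperbolic manifolds of Kervaire invariant one in every dimension in which this invariant occurs. It also follows that for $n\equiv 1,2$ modulo $8$ there are closed hyperbolic spin manifolds with non-zero $\alpha$-invariant (Theorem \ref{thm:spin}). These carry harmonic spinors for every Riemannian metric. For surfaces this is classical \cite{Atiyah}; harmonic spinors for the hyperbolic metric of a $4$-manifold were found in \cite{RRT} by an equivariant index computation.

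The argument is arranged as follows. Section \ref{sec:prelim} collects the topological and arithmetic results on which we rely. In Section \ref{sec:faces} we study complexes made of totally geodesic pieces of $M$ and prove that they embed in finite covers. In Section \ref{sec:main} we build such a complex out of a given framed manifold and compute the bordism class of the resulting cover.

The basic construction is a fibre product. A closed framed manifold $N$, once a point is removed, immerses in the torus $T^n$. A system of $n$ orthogonal hypersurfaces in $M$ defines a map $M\to T^n$. The fibre product of the two maps is immersed in $M$ and projects to $N$. This is the strict hyperbolisation of Charney and Davis \cite{CD}, applied to a cube complex which is locally part of the standard grid. The first difficulty is to turn the immersion into an embedding in a finite cover. For this we show that the fundamental group has quasiconvex image and use the separability theorem of Bergeron, Haglund and Wise \cite{BHW}. To follow a combination theorem by a separability argument is a well established procedure; see \cite{BakerCooper} and, for the construction of maps of non-zero degree in dimension three, \cite{Sun,LiuSun}.

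The second difficulty is that the stable stems are finite, so that a map $M\to T^n$ of large degree may lose all information. We need hypersurfaces with exactly one common point. In \cite{CD} these are found in certain congruence manifolds, whereas we require them in a cover of a prescribed manifold. We obtain them in Section \ref{sec:faces} by applying the embedding theorem to one stratum after another. The statement is akin to the connected intersection theorem of \cite{HaglundWise}.

At this stage we have a map from a finite cover of $M$ to $N$ which is bordant to the identity up to an error term. This is a domination result, of the kind considered in \cite{KotschickLoeh,Gaifullin,Sun,LiuSun}. It does not yet say anything about the stable stem, because the error term is itself an unknown element of that group. It comes from the part of the cover supplied by separability, over which we have no control. This is the third difficulty, and we overcome it with the theorem of Kahn and Priddy \cite{KP1,KP2}. That theorem allows us to represent the desired class by a \emph{covering} of a framed manifold $N$, with degree equal to the order of the stem. We carry out the construction for $N$ and pull the covering back. The error term is then multiplied by the degree and vanishes.

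The method has its limits. We give no bound for the degrees of the covers, and we do not claim that they can be taken regular or congruence. We depend on a supply of totally geodesic hypersurfaces, so the remaining arithmetic hyperbolic manifolds and the other locally symmetric spaces are not treated. Finally, in spin bordism we realise only those classes which come from framed manifolds.

\newpage
\section{Framed Bordism and Wall Systems}
\label{sec:prelim}

Here we fix notation, state the results to be quoted, and draw two consequences from them. Throughout the paper $n\geq 2$ and manifolds are smooth.

\subsection{Framed bordism}

A \emph{framing} of a manifold is a homotopy class of stable trivialisations of its tangent bundle. Framings pull back under local diffeomorphisms. A covering of a framed manifold will always carry the framing obtained in this way.

For a space $X$ let $\Om_n(X)$ be the bordism group of maps $f:N\to X$, where $N$ is a closed framed $n$-manifold, and write $[N,f]$ for the class of $f$. For a point we write $\Om_n$ and $[N]$. The group $\Om_n$ is the $n$th stable stem and is finite \cite{Serre}. We put
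$$
k=|\Om_n|.
$$
Let $X$ be path connected with base point $x_0$. Constant maps identify $\Om_n$ with a subgroup of $\Om_n(X)$, and this subgroup is the kernel of the natural map to the relative group $\Om_n(X,x_0)$.

\begin{theorem}{\rm (Kahn--Priddy)}
\label{thm:KP}
Let $p$ be a prime. Every element of the $p$-primary part of $\Om_n$ has the form $[\tilde N]-p[N]$, where $N$ is a closed framed $n$-manifold and $\tilde N\to N$ is a $p$-sheeted covering.
\end{theorem}
\prf
By \cite{KP1,KP2} the transfer of the universal $p$-sheeted covering maps the reduced stable homotopy of $B\Sigma_p$ onto the $p$-primary part of the stable stems in positive degrees; see also \cite{AdamsLoop}, Chapter 4. In terms of bordism, the transfer takes a map $N\to B\Sigma_p$ to the covering $\tilde N$ which it classifies. A reduced class is the difference between such a map and the constant map on $N$, so its image is $[\tilde N]-p[N]$.
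\qed

\begin{proposition}
\label{pro:cover}
Let $X$ be path connected and let $\xi\in\Om_n(X)$. There are a closed connected framed $n$-manifold $N$, a connected $k$-sheeted covering $\tilde N\to N$ and a map $g:\tilde N\to X$ with $[\tilde N,g]=\xi$.
\end{proposition}
\prf
Write $\xi=[V,h]$. Let $N_0=S^1\times S^{n-1}$, with any framing, and let $\tilde N_0$ be a connected $k$-sheeted covering of it. Decompose
$$
[V]-[\tilde N_0]=\sum_{p|k}\alpha_p
$$
into its primary parts. For each prime $p$ dividing $k$ choose a $p$-sheeted covering of a manifold $N_p$ which represents $\alpha_p$ as in Theorem \ref{thm:KP}, and add $k-p$ trivial sheets. This gives a $k$-sheeted covering $\tilde N_p\to N_p$ with $[\tilde N_p]=\alpha_p+k[N_p]=\alpha_p$.

Let $N'$ be the disjoint union of $V$, $N_0$ and the $N_p$. Let $\tilde N'$ be the $k$-sheeted covering consisting of $k$ copies of $V$, of $\tilde N_0$ and of the $\tilde N_p$. Define $g':\tilde N'\to X$ to be $h$ on the first copy of $V$ and constant elsewhere. Then
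$$
[\tilde N',g']=\xi+(k-1)[V]+[\tilde N_0]+\sum_{p|k}\alpha_p=\xi+k[V]=\xi.
$$
Now attach $1$-handles to $N'\times[0,1]$ along $N'\times\{1\}$, compatibly with the orientation, so that the new end $N$ is connected. The framing and the covering extend over the handles, and $g'$ extends over their lifts because $X$ is path connected. We obtain a $k$-sheeted covering $\tilde N\to N$ and a map $g$ with $[\tilde N,g]=\xi$. The manifold $N$ contains $N_0$ with finitely many discs removed. The covering is connected over this subset, so $\tilde N$ is connected.
\qed

\begin{lemma}
\label{lem:immersion}
Let $N$ be a closed connected framed $n$-manifold and let $y_0\in N$. There is an immersion $\iota:N\smallsetminus\{y_0\}\to\R^n$ which pulls back the standard framing to the given one.
\end{lemma}
\prf
The manifold $N\smallsetminus\{y_0\}$ has the homotopy type of a complex of dimension at most $n-1$, and ${\rm O}/{\rm O}(n)$ is $(n-1)$-connected. So on this manifold the framing comes from a trivialisation of the tangent bundle itself. By the theorem of Hirsch and Phillips \cite{Hirsch,Phillips}, every trivialisation of the tangent bundle of a connected non-compact $n$-manifold is homotopic to the differential of an immersion into $\R^n$.
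\qed

\subsection{Manifolds of simplest type}

Let $E\subset\R$ be a totally real number field with ring of integers $\mathcal O$. Let $q$ be a quadratic form on $E^{n+1}$ of signature $(n,1)$ which becomes positive definite under every other embedding of $E$. We write $\langle\cdot,\cdot\rangle$ for the bilinear form with $\langle x,x\rangle=q(x)$. Hyperbolic space $\HH^n$ is one sheet of the hyperboloid $q=-1$ in $\R^{n+1}$, and we write $d$ for its distance function.

Let $M=\Ga\bs\HH^n$ be a closed hyperbolic manifold. We say that $M$ is \emph{of simplest type} if, for some such $q$, the group $\Ga$ is commensurable with the group of elements of ${\rm O}(q,\mathcal O)$ which preserve $\HH^n$. The compactness of $M$ implies that $q$ is anisotropic over $E$. Such manifolds exist in every dimension, for instance with $E=\Q(\sqrt2)$ and $q=-\sqrt2\,x_0^2+x_1^2+\dots+x_n^2$. Their connected finite covers are again of simplest type.

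\begin{theorem}{\rm (Sullivan)}
\label{thm:Sullivan}
Every closed hyperbolic manifold has a connected finite cover which admits a framing.
\end{theorem}
\prf
See \cite{Sullivan}, and also \cite{Okun}.
\qed

A subgroup $\La\subset\Ga$ is \emph{quasiconvex} if the geodesic segments joining the points of a $\La$-orbit in $\HH^n$ stay within a bounded distance of that orbit.

\begin{theorem}
\label{thm:separable}
Let $M=\Ga\bs\HH^n$ be closed and of simplest type, let $\La\subset\Ga$ be quasiconvex and let $C\subset\La\bs\HH^n$ be compact. There is a subgroup $\Ga'\supset\La$ of finite index in $\Ga$ such that $C$ maps injectively to $\Ga'\bs\HH^n$.
\end{theorem}
\prf
By \cite{BHW} the group $\La$ is an intersection of subgroups of finite index in $\Ga$. The statement is the geometric form of this property given in \cite{Scott}, Lemma 1.4.
\qed

We shall also use the fact that local quasigeodesics are quasigeodesics. For a rectifiable path $\sigma$ in $\HH^n$ let $l(\sigma)$ be its length and $d(\sigma)$ the distance between its endpoints.

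\begin{lemma}
\label{lem:localglobal}
There are constants $R\geq\lambda\geq 1$, depending only on $n$, with the following property. Suppose that every subpath $\sigma$ of a rectifiable path in $\HH^n$ with $l(\sigma)\leq R$ satisfies $l(\sigma)\leq d(\sigma)+2n+1$. Then every subpath satisfies $l(\sigma)\leq\lambda d(\sigma)+\lambda$.
\end{lemma}
\prf
This is \cite{CDP}, Chapter 3, Theorem 1.4. We may arrange $R\geq\lambda$, since increasing $R$ only strengthens the hypothesis.
\qed

The constants $R$ and $\lambda$ are fixed from now on.

\subsection{Wall systems}

Let $Y_1,\dots,Y_n$ be closed, embedded, two-sided, totally geodesic hypersurfaces in $M$ which have a common point. The components of the preimage of $Y_i$ in $\HH^n$ are hyperplanes, which we call the \emph{walls of index $i$}. We say that $Y_1,\dots,Y_n$ is a \emph{wall system} if

a) distinct walls of the same index are at distance greater than $R$;

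b) walls of different indices are orthogonal or at distance greater than $R$.

\noindent
For $I\subset\{1,\dots,n\}$ we put $Y_I=\bigcap_{i\in I}Y_i$, with $Y_\varnothing=M$. This is a closed totally geodesic submanifold of codimension $|I|$, possibly disconnected.

The following congruence argument is the one used in \cite{CD}, Section 6.

\begin{proposition}
\label{pro:walls}
Every closed manifold of simplest type has a connected finite cover which carries a wall system.
\end{proposition}
\prf
Choose an orthogonal basis $e_0,\dots,e_n$ of $E^{n+1}$ with $q(e_i)\in\mathcal O$ for all $i$ and $q(e_0)<0$. Let $A$ be the largest absolute value of a conjugate of one of the $q(e_i)$, and choose an integer $m>A(1+\cosh R)$. Let $\Ga_1\subset\Ga$ consist of the elements whose matrix in this basis has entries in $\mathcal O$ and is congruent to the identity modulo $m$. This subgroup has finite index. For $1\leq i\leq n$ let $H_i=\HH^n\cap e_i^\perp$. These hyperplanes have a common point on the line $\R e_0$.

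Let $\ga\in\Ga_1$ and $1\leq i,j\leq n$. Then
$$
\langle\ga e_i,e_j\rangle=\langle e_i,e_j\rangle+m\theta
$$
with $\theta\in\mathcal O$. Under any embedding of $E$ other than the given one, the Cauchy--Schwarz inequality shows that the image of $m\theta$ has absolute value at most $2A<m$. If $\theta\neq0$, its norm is a non-zero integer, and therefore $|\theta|\geq1$. In that case
$$
\frac{|\langle\ga e_i,e_j\rangle|}{\sqrt{q(e_i)q(e_j)}}\geq\frac{m-A}{A}>\cosh R,
$$
so that $\ga H_i$ and $H_j$ are at distance greater than $R$. If $\theta=0$ and $i\neq j$, they are orthogonal. If $\theta=0$ and $i=j$, then $q(\ga e_i-e_i)=0$, and so $\ga e_i=e_i$ because $q$ is anisotropic.

Thus the distinct translates of $H_i$ under $\Ga_1$ are more than $R$ apart, and the stabiliser of $H_i$ preserves its two sides. The images of $H_1,\dots,H_n$ in $\Ga_1\bs\HH^n$ form a wall system.
\qed

\section{Analysis of Face Complexes}
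\label{sec:faces}

In this section $M=\Ga\bs\HH^n$ is a closed manifold of simplest type with a wall system $Y_1,\dots,Y_n$. The family of walls is locally finite, and at most $n$ walls can be pairwise orthogonal.

\subsection{Faces}

A wall $H$ divides $\HH^n$ into three convex sets, namely $H$ and two open half-spaces. The one which contains a point $x$ is called the \emph{position} of $x$ relative to $H$. The \emph{face} $F(x)$ is the intersection, over all walls, of the closures of the positions of $x$. It is closed and convex. If $y\in F(x)$, then $F(y)\subset F(x)$, and all points of the half-open segment $[x,y)$ have the same positions as $x$.

\begin{lemma}
\label{lem:project}
Let $H_1,\dots,H_r$ be pairwise orthogonal walls, all within distance $t\leq R$ of a point $x$. There is a point $y\in H_1\cap\dots\cap H_r$ with $d(x,y)\leq nt$ which has the same position as $x$ relative to every other wall.
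\end{lemma}
\prf
Let $e$ be a unit normal vector of $H_1$. The orthogonal projection of $x$ to $H_1$ is
$$
x_1=\frac{x-\langle x,e\rangle e}{\sqrt{1+\langle x,e\rangle^2}},
$$
and $d(x,x_1)\leq t$. If $H$ is a wall orthogonal to $H_1$, this formula shows that $x_1$ and $x$ have the same position relative to $H$, and that $d(x_1,H)\leq d(x,H)$. Every remaining wall other than $H_1$ is more than $R$ away from $H_1$, so it misses the segment $[x,x_1]$. We now project $x_1$ to $H_2$, and so on. After $r\leq n$ steps we reach the required point.
\qed

\begin{lemma}
\label{lem:shortcut}
Let $x,x'\in\HH^n$ with $d(x,x')\leq R$. There is a point $w\in F(x)\cap F(x')$ with
$$
d(x,w)+d(w,x')\leq d(x,x')+2n.
$$
\end{lemma}
\prf
Let $H_1,\dots,H_r$ be the walls relative to which $x$ and $x'$ have different positions. If there are none we take $w=x$. Each $H_i$ meets the segment $[x,x']$ in a point $x_i$, so these walls are pairwise orthogonal. Let $S_i$ be the set of points of the segment within distance $1$ of $H_i$. It is a closed interval containing $x_i$.

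For $i\neq j$ let $u$ be the projection of $x_i$ to $H_j$, which lies in $H_i\cap H_j$. Then $[x_i,u]\subset H_i$ and $[u,x_j]\subset H_j$. Each side of a hyperbolic triangle lies within distance $1$ of the union of the other two, so $[x_i,x_j]\subset S_i\cup S_j$. Hence $S_i$ meets $S_j$. Finitely many intervals which meet in pairs have a common point, which we call $x''$.

Apply Lemma \ref{lem:project} to $x''$ with $t=1$. We get $w\in H_1\cap\dots\cap H_r$ with $d(x'',w)\leq n$, which gives the inequality. Relative to every other wall the points $x$, $x'$, $x''$ and $w$ have the same position. So $w\in F(x)\cap F(x')$.
\qed

\subsection{Face complexes}

For a continuous map $j:Z\to M$ let $\hat Z=Z\times_M\HH^n$ be the induced covering of $Z$, with group $\Ga$, and let $\hat\jmath:\hat Z\to\HH^n$ be the projection. We call $(Z,j)$ a \emph{face complex} if

a) the space $Z$ is compact, connected and Hausdorff;

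b) the map $j$ is locally injective;

c) for each $z\in\hat Z$, with $x=\hat\jmath(z)$, there is a continuous section $s_z:F(x)\to\hat Z$ of $\hat\jmath$ with $s_z(x)=z$.

\noindent
Since $\hat Z$ is Hausdorff and $\hat\jmath$ is locally injective, two sections over a connected set which agree at one point agree everywhere. In particular $s_z$ is unique. By the length of a path in $\hat Z$ we mean the length of its image in $\HH^n$.

\begin{lemma}
\label{lem:near}
Let $(Z,j)$ be a face complex and let $z\in\hat Z$. For all $z'$ in some neighbourhood of $z$ the section $s_{z'}$ extends $s_z$. The space $\hat Z$ is locally path connected, and any two points in the same component are joined by a path of finite length.
\end{lemma}
\prf
Let $V$ be a compact neighbourhood of $z$ on which $\hat\jmath$ is injective, and put $x=\hat\jmath(z)$. The compact set $\hat\jmath(\partial V)$ does not contain $x$. Choose an open ball $B$ about $x$ which misses this set and all walls not passing through $x$.

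Let $z'$ be an interior point of $V$ with $x'=\hat\jmath(z')\in B$. Then $x\in F(x')$. The image of the segment $[x',x]$ under $s_{z'}$ cannot meet $\partial V$, so it stays in $V$ and ends at $z$. Thus $s_{z'}(x)=z$, and $s_{z'}$ restricts to $s_z$ on $F(x)\subset F(x')$. We have also joined $z'$ to $z$ by a path of finite length inside $V$. As $V$ may be taken arbitrarily small, the remaining claims follow.
\qed

\begin{lemma}
\label{lem:short}
Let $z,z'\in\hat Z$ be joined by a path of length at most $R$, and let $x,x'$ be their images in $\HH^n$. Then $z$ and $z'$ are joined by a path of length at most $d(x,x')+2n$. If $x=x'$, then $z=z'$.
\end{lemma}
\prf
Let $z(t)$ be the given path and $x(t)$ its image. The walls met by $x(t)$ are within distance $R$ of $x$ and of one another, so they are pairwise orthogonal. Lemma \ref{lem:project} gives a point $y$ which lies on all of them and has the same position as $x$ relative to the other walls. Relative to those other walls the position of $x(t)$ is constant. Hence $y\in F(x(t))$ for every $t$.

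By Lemma \ref{lem:near} the point $s_{z(t)}(y)$ is locally constant in $t$, so $s_z(y)=s_{z'}(y)$. The two sections therefore agree on the convex set $F(x)\cap F(x')$. If $x=x'$, this gives $z=z'$. In general, take $w$ as in Lemma \ref{lem:shortcut}. The images of $[x,w]$ under $s_z$ and of $[w,x']$ under $s_{z'}$ together form the required path.
\qed

\subsection{The embedding theorem}

\begin{theorem}
\label{thm:embed}
Let $(Z,j)$ be a face complex. There is a connected finite cover $M'\to M$ such that $j$ lifts to an embedding $Z\to M'$.
\end{theorem}
\prf
Let $Z_0$ be a component of $\hat Z$ and let $\La\subset\Ga$ be its stabiliser. Since $Z$ is connected and locally path connected, we have $Z=\La\bs Z_0$.

Let $z,z'\in Z_0$. Choose a path between them whose length exceeds the infimum of the lengths of such paths by less than $1$. By Lemma \ref{lem:short}, the image $\sigma$ of any subpath of length at most $R$ satisfies $l(\sigma)\leq d(\sigma)+2n+1$, since otherwise the whole path could be shortened by more than $1$. Lemma \ref{lem:localglobal} now gives
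\begin{equation}
\label{eqn:quasi}
l(\sigma)\leq\lambda d(\sigma)+\lambda
\end{equation}
for the image $\sigma$ of every subpath.

If $\hat\jmath(z)=\hat\jmath(z')$, then by (\ref{eqn:quasi}) the path has length at most $\lambda\leq R$, and Lemma \ref{lem:short} shows that $z=z'$. So $\hat\jmath$ is injective on $Z_0$. As it is $\La$-equivariant, it induces an injective map $Z\to\La\bs\HH^n$ which lifts $j$.

Since $Z$ is compact, the set $\hat\jmath(Z_0)$ lies within a bounded distance of the $\La$-orbit of any one of its points. By (\ref{eqn:quasi}), any two points of this orbit are joined inside $\hat\jmath(Z_0)$ by a quasigeodesic with constants $\lambda$. Such a path is at uniformly bounded Hausdorff distance from the segment with the same endpoints (\cite{CDP}, Chapter 3). Hence $\La$ is quasiconvex. We conclude by applying Theorem \ref{thm:separable} to the image of $Z$.
\qed

\subsection{Wall systems with one vertex}

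We say that a wall system \emph{has one vertex} if every $Y_I$ is connected. In that case $Y_1\cap\dots\cap Y_n$ is a single point $v$, the vertex.

\begin{proposition}
\label{pro:vertex}
There is a connected finite cover of $M$ which carries a wall system with one vertex.
\end{proposition}
\prf
Fix a point $v\in Y_1\cap\dots\cap Y_n$. By descending induction on $|I|$ we construct, for each $I\subset\{1,\dots,n\}$,

(1) a connected finite covering $Z_I$ of the component of $Y_I$ containing $v$;

(2) embeddings $Z_J\subset Z_I$ for all $J\supset I$, compatible with one another and with the maps to $M$, such that
\begin{equation}
\label{eqn:intersect}
Z_J\cap Z_{J'}=Z_{J\cup J'}
\end{equation}
in $Z_I$ for all $J,J'\supset I$.

For $I=\{1,\dots,n\}$ we take $Z_I=\{v\}$. Suppose that the $Z_J$ have been constructed for all $J\supsetneq I$. Let $B_I$ be the space obtained by gluing them together along the embeddings in (2). By (\ref{eqn:intersect}), for each point $z\in Z_J$ there is a largest set $K\supset J$ with $z\in Z_K$. Neither this set nor the corresponding point of $Z_K$ changes under the gluing maps. Hence each $Z_J$ embeds in $B_I$, and (\ref{eqn:intersect}) holds in $B_I$.

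We claim that $B_I$, with its map to $M$, is a face complex. It is the quotient of a compact Hausdorff space by a closed equivalence relation, and so is compact and Hausdorff. It is connected because the $Z_J$ are connected and have a common point.

To check local injectivity, let $z\in B_I$ and let $K$ be the largest set with $z\in Z_K$. Let $B$ be a small open ball about the image of $z$ in $M$. For $I\subsetneq J\subset K$ let $V_J$ be the sheet of $Z_J$ over $B\cap Y_J$ which contains $z$. The union of the $V_J$ is a neighbourhood of $z$, and $V_{J\cup J'}\subset V_J\cap V_{J'}$. If a point of $V_J$ and a point of $V_{J'}$ have the same image, then this image lies in $B\cap Y_{J\cup J'}$. Both points must then equal the point of $V_{J\cup J'}$ above it.

To check that faces lift, let $z\in Z_J$ and let $x\in\HH^n$ have the same image in $M$. Let $P$ be the intersection of the walls through $x$ with indices in $J$. It is simply connected and maps to $Y_J$, so this map lifts to a map $P\to Z_J$ sending $x$ to $z$. Since $F(x)\subset P$, we obtain the required section. This proves the claim.

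By Theorem \ref{thm:embed} the space $B_I$ embeds in a connected finite cover of $M$. It lies in the preimage of $Y_I$, and we define $Z_I$ to be the component of this preimage which contains it. Then (1) and (2) hold for $I$.

At the end of the induction $Z_\varnothing$ is a connected finite cover of $M$, and $Z_{\{i\}}$ is a component of the preimage of $Y_i$. These $n$ hypersurfaces form a wall system. By (\ref{eqn:intersect}) their intersections are the connected manifolds $Z_I$.
\qed

\begin{lemma}
\label{lem:facevertex}
If the wall system has one vertex $v$, then every face contains a lift of $v$.
\end{lemma}
\prf
In the given face choose a point $x$ which lies on as many walls as possible. Let $I$ be the set of their indices and $P$ their intersection. Since $Y_I$ is connected, $P$ maps onto it, and so $P$ contains a lift $\hat v$ of $v$. If $|I|<n$, then $\hat v$ lies on a further wall. The first point of $[x,\hat v]$ which lies on a further wall belongs to $F(x)$, contrary to the choice of $x$. So $|I|=n$ and $x$ is a lift of $v$.
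\qed

\section{A Realisation Theorem for Framed Bordism}
\label{sec:main}

Recall that $n\geq2$ and that coverings always carry the lifted framing.

\begin{theorem}{\rm (Realisation Theorem)}
\label{thm:main}
Let $M$ be a closed hyperbolic $n$-manifold of simplest type with a framing. Let $X$ be a path connected space and let $\xi\in\Om_n(X)$. There are a connected finite cover $\tilde M\to M$ and a map $h:\tilde M\to X$ such that
$$
[\tilde M,h]=\xi.
$$
In particular, every element of the $n$th stable stem is represented by a connected finite cover of $M$.
\end{theorem}

By Theorem \ref{thm:Sullivan}, manifolds $M$ as in the statement exist in every dimension $n\geq2$. We may first replace $M$ by any connected finite cover. Since $\Ga$ is residually finite, the injectivity radius of $\tilde M$ can therefore be made as large as we please.

Our second result concerns the invariant $\alpha:\Omega_n^{\rm spin}\to KO_n$. For $n\equiv1,2$ modulo $8$ its target is $\Z/2$, and it is the mod $2$ index of the Dirac operator \cite{Hitchin}.

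\begin{theorem}
\label{thm:spin}
Let $n\equiv 1$ or $2$ modulo $8$, and let $M$ be a closed hyperbolic $n$-manifold of simplest type with a spin structure. There is a connected finite cover $\tilde M$ such that $\alpha(\tilde M)\neq0$ for the lifted spin structure. Consequently $\tilde M$ is not a spin boundary, and it has a non-zero harmonic spinor for every Riemannian metric.
\end{theorem}

The next four subsections are devoted to Theorem \ref{thm:main}, and the last one to Theorem \ref{thm:spin}.

\subsection{The map to the torus}

Let $M$ be as in Theorem \ref{thm:main}. By Propositions \ref{pro:walls} and \ref{pro:vertex} we may assume that $M$ carries a wall system $Y_1,\dots,Y_n$ with one vertex $v$. Since $Y_i$ is two-sided, there is a smooth map $\varphi_i:M\to\R/\Z$ which has $0$ as a regular value and satisfies $\varphi_i^{-1}(0)=Y_i$. Indeed, let $\varphi_i$ run from $-\frac12$ to $\frac12$ across a tubular neighbourhood of $Y_i$, and let it be $\frac12$ elsewhere. Put
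$$
\varphi=(\varphi_1,\dots,\varphi_n):M\to T^n=\R^n/\Z^n.
$$
Then $\varphi^{-1}(0)=\{v\}$, and $\varphi$ is a local diffeomorphism at $v$. Changing the sign of $\varphi_1$ if necessary, we may assume that it takes the orientation given by the framing at $v$ to the standard one. As $M$ is compact, there is an open ball $B_0$ about $0$ in $T^n$ such that
\begin{equation}
\label{eqn:ball}
\varphi:\varphi^{-1}(B_0)\to B_0
\end{equation}
is an orientation preserving diffeomorphism. A framing of a ball is determined by its orientation, so (\ref{eqn:ball}) preserves framings.

We divide $\R^n$ into the unit cubes with vertices in $\Z^n$. For $u\in\R^n$ let $Q(u)$ be the smallest closed cell of this decomposition which contains $u$.

\begin{lemma}
\label{lem:cubes}
Let $\hat\varphi:\HH^n\to\R^n$ be a lift of $\varphi$. Then $\hat\varphi(F(x))\subset Q(\hat\varphi(x))$ for all $x\in\HH^n$.
\end{lemma}
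\prf
The coordinate $\hat\varphi_i$ is an integer exactly on the walls of index $i$. Let $y\in F(x)$. All points of $[x,y)$ lie on the same walls as $x$. So along this segment each $\hat\varphi_i$ is either a constant integer or never an integer. The image of the segment thus lies in the closed set $Q(\hat\varphi(x))$, and so does $\hat\varphi(y)$.
\qed

\subsection{The fibre product}

Let $N$ be a closed connected framed $n$-manifold. Choose a coordinate chart $\R^n\subset N$ with origin $y_0$. For $s>0$ let $N_s$ be the complement in $N$ of the open disc of radius $s$ in this chart. It is compact and connected. Let $\iota:N\smallsetminus\{y_0\}\to\R^n$ be an immersion as in Lemma \ref{lem:immersion}. After multiplying $\iota$ by a large positive constant, we may assume that each $y\in N_{1/2}$ has a neighbourhood in $N_{1/4}$ which $\iota$ maps diffeomorphically onto the open ball of radius $2\sqrt n$ about $\iota(y)$.

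By a \emph{cube} in $N$ we mean the image of a continuous section of $\iota$ over one of the closed unit cubes. Let $K$ be the union of all cubes which meet $N_{1/2}$. Then $N_{1/2}\subset K\subset N_{1/4}$. A cube is determined by its centre, and only finitely many points of $N_{1/4}$ map to centres of unit cubes. So $K$ is a finite union of cubes, and it is compact and connected. By uniqueness of sections, two cubes which meet have a common vertex. Hence the graph formed by the vertices and edges of the cubes of $K$ is connected.

Define
$$
Z=\{(y,m)\in K\times M:\ \iota(y)\equiv\varphi(m)\ {\rm mod}\ \Z^n\},
$$
and let $\pi:Z\to K$ and $j:Z\to M$ be the projections.

\begin{lemma}
\label{lem:product}
The pair $(Z,j)$ is a face complex.
\end{lemma}
\prf
The space $Z$ is compact and Hausdorff. The map $j$ is locally injective because $K\to T^n$ is.

A point $z$ of $\hat Z$ is a pair $(y,x)\in K\times\HH^n$ such that $\iota(y)=\hat\varphi(x)$ for a suitable lift $\hat\varphi$ of $\varphi$. Choose a cube of $K$ containing $y$, and let $\tau$ be the section of $\iota$ which defines it. The domain of $\tau$ contains $Q(\iota(y))$. By Lemma \ref{lem:cubes} the formula
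$$
s_z(x')=\left(\tau(\hat\varphi(x')),x'\right)
$$
defines a section over $F(x)$ with $s_z(x)=z$.

It remains to prove that $Z$ is connected. By Lemma \ref{lem:facevertex} and the existence of the sections $s_z$, every point of $Z$ can be joined by a path to a point of the form $(y,v)$. Here $\iota(y)\in\Z^n$, so $y$ is a vertex of $K$. Now let $y,y'$ be the ends of an edge of $K$ in the $i$th coordinate direction. The intersection of the $Y_l$ with $l\neq i$ is a circle through $v$. On it all $\varphi_l$ with $l\neq i$ vanish, while $\varphi_i$ vanishes only at $v$, and does so transversally. So, on going once round this circle in the appropriate direction, a lift of $\varphi$ runs from $\iota(y)$ to $\iota(y')$ without leaving the segment between them. This gives a path in $Z$ from $(y,v)$ to $(y',v)$. As the graph of vertices and edges is connected, so is $Z$.
\qed

By Theorem \ref{thm:embed} the map $j$ lifts to an embedding of $Z$ in a connected finite cover $M'$ of $M$. Let $N^\circ$ be the interior of $N_{1/2}$ and let $U=\pi^{-1}(N^\circ)$. Since $N^\circ\to T^n$ is a local diffeomorphism, $U$ is a manifold and $j:U\to M$ is a local diffeomorphism. We may therefore regard $U$ as an open subset of $M'$. The map $\pi:U\to N^\circ$ is smooth and proper.

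Let $c:N\to N$ be a map which is homotopic to the identity and sends the closed unit disc of the chart to $y_0$. Define $f:M'\to N$ by
$$
f=c\circ\pi\ \text{ on }U,\qquad f=y_0\ \text{ on }M'\smallsetminus U.
$$
This map is continuous, since it is equal to $y_0$ outside the compact subset $\pi^{-1}(N_1)$ of $U$.

\subsection{Computing $[M',f]$}

\begin{proposition}
\label{pro:class}
There is an element $\beta\in\Om_n$ such that, in $\Om_n(N)$,
\begin{equation}
\label{eqn:error}
[M',f]=[N,\id]+\beta.
\end{equation}
\end{proposition}
\prf
We shrink the immersion. Choose $0<\delta<1$ so small that the image of $\delta\iota(N_{1/2})$ in $T^n$ lies in $B_0$, and set
$$
W=\{(y,t,m)\in N^\circ\times[\delta,1]\times M:\ t\iota(y)\equiv\varphi(m)\ {\rm mod}\ \Z^n\}.
$$
The map $(y,t)\mapsto(t\iota(y),t)$ is a local diffeomorphism from $N^\circ\times[\delta,1]$ to $T^n\times[\delta,1]$. Hence $W$ is a manifold with boundary, and its projection to $M\times[\delta,1]$ is a local diffeomorphism. We use this projection to lift the framing of $M$ to $W$. The projection $W\to N^\circ$, which we again call $\pi$, is proper.

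The part of $\partial W$ where $t=1$ is $U$, with the framing it has as a subset of $M'$. By (\ref{eqn:ball}), the part where $t=\delta$ is mapped diffeomorphically onto $N^\circ$ by $\pi$. Its framing is the pullback of the standard one under $\delta\iota$, and so by Lemma \ref{lem:immersion} it is the given framing of $N$.

By Sard's theorem there is $s\in(\frac12,1)$ such that $\pi$ and its restriction to $\partial W$ are transverse to $\partial N_s$. The preimage of $N_s$ in $W$ is then a compact framed manifold with corners. Its boundary consists of $U_s=U\cap\pi^{-1}(N_s)$, a copy of $N_s$, and the preimage of $\partial N_s$. The map $c\circ\pi$ sends the last of these to $y_0$. Thus
$$
[U_s,c\circ\pi]=[N_s,c]\quad\text{in }\Om_n(N,y_0).
$$
The map $f$ is equal to $y_0$ outside $U_s$, so the left hand side is the image of $[M',f]$. In the same way the right hand side is the image of $[N,c]=[N,\id]$. The difference of these two classes therefore lies in $\Om_n$.
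\qed

\subsection{Removing the error term}

We now prove Theorem \ref{thm:main}. Given $\xi\in\Om_n(X)$, choose a connected $k$-sheeted covering $\tilde N\to N$ and a map $g:\tilde N\to X$ as in Proposition \ref{pro:cover}. Apply the construction above to the base $N$. We obtain a connected finite cover $M'$ of $M$ and a map $f:M'\to N$ satisfying (\ref{eqn:error}). Let $\tilde M\to M'$ be the pullback of $\tilde N$ under $f$, and let $\tilde f:\tilde M\to\tilde N$ be the natural map.

A constant map has degree zero, so (\ref{eqn:error}) shows that $f$ has degree one. Hence $f$ is surjective on fundamental groups, and $\tilde M$ is connected because $\tilde N$ is. Thus $\tilde M$ is a connected finite cover of $M$.

The covering $\tilde N\to N$ can be pulled back to any framed manifold or bordism which maps to $N$. This defines a homomorphism $\Om_n(N)\to\Om_n(\tilde N)$. It sends $[M',f]$ to $[\tilde M,\tilde f]$ and $[N,\id]$ to $[\tilde N,\id]$. The pullback under a constant map is the trivial covering with $k$ sheets, so $\beta$ is sent to $k\beta$. This is zero, since $k$ is the order of $\Om_n$. Equation (\ref{eqn:error}) therefore becomes
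$$
[\tilde M,\tilde f]=[\tilde N,\id]\quad\text{in }\Om_n(\tilde N).
$$
With $h=g\circ\tilde f$ we get $[\tilde M,h]=[\tilde N,g]=\xi$. This proves Theorem \ref{thm:main}.
\qed

\subsection{The $\alpha$-invariant}

Let $M$ be as in Theorem \ref{thm:spin}. By Theorem \ref{thm:Sullivan} it has a connected finite cover $M_1$ with a framing, which we may take to induce the lifted orientation. The spin structure defined by this framing differs from the lifted spin structure by an element of $H^1(M_1,\Z/2)$. This element vanishes on a connected cover $M_2$ of degree at most two. So on $M_2$, and on all its covers, the two spin structures agree.

By \cite{AdamsJ}, Theorem 1.2, for $n\equiv1,2$ modulo $8$ there is an element $\mu_n\in\Om_n$ whose image in $KO_n$ is non-zero. This image is the $\alpha$-invariant of any framed manifold representing $\mu_n$. By Theorem \ref{thm:main} there is a connected finite cover $\tilde M$ of $M_2$ with $[\tilde M]=\mu_n$, and hence $\alpha(\tilde M)\neq0$. The invariant $\alpha$ vanishes on spin boundaries, and it vanishes whenever the Dirac operator of some metric is invertible \cite{Hitchin}. This proves Theorem \ref{thm:spin}.
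\qed

\end{document}
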